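\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{The Tur\'an numbers of ordered trees and forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\ex}{ex}
\newcommand{\Ent}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\subs}{\subseteq}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
Let $H$ be an ordered forest whose vertices can be split into two independent intervals, and let $\ex_<(n,H)$ be the largest size of an $n$-vertex ordered graph avoiding $H$. We prove that $\ex_<(n,H)\le n2^{O(\sqrt{\log n})}$, and we determine exactly which trees attain this bound. If a tree is ``degenerate'' with respect to both intervals, then it satisfies the bound $n(\log n)^{O(1)}$ conjectured by Pach and Tardos. Every other tree has Tur\'an number $n2^{\Theta(\sqrt{\log n})}$. This dichotomy fails for forests: for every integer $j\ge2$ we construct a forest with Tur\'an number $n2^{\Theta((\log n)^{1/j})}$.
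\end{abstract}

\section{Introduction}

An \emph{ordered graph} is a graph with linearly ordered vertices, and copies of one ordered graph in another are required to respect the orders. The \emph{Tur\'an number} $\ex_<(n,H)$ is the largest number of edges in an ordered graph on $n$ vertices with no copy of $H$. It can be $n^{1+o(1)}$ only if $H$ is a forest of \emph{interval chromatic number} 2, meaning that its vertices split into two independent intervals. This paper is about the growth rates that occur for such forests.

We work with 0-1 matrices. The \emph{weight} $w(A)$ of a matrix is its number of ones. We say that $A$ \emph{contains} a \emph{pattern} $P$ if some submatrix of $A$ has a one wherever $P$ does, and we write $\ex(n,P)$ for the largest weight of an $n\times n$ matrix not containing $P$. A pattern is the adjacency matrix of an ordered bipartite graph $H_P$, in which the rows come before the columns. We call $P$ \emph{acyclic} if $H_P$ is a forest, and a \emph{tree} if $H_P$ is a tree. Pach and Tardos \cite{PT06} showed that
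\begin{equation}\label{eq:equiv}
\ex(\lfloor n/2\rfloor,P)-O(n)\le\ex_<(n,H_P)=O(\ex(n,P)\log n),
\end{equation}
so the two settings are equivalent for our purposes. They conjectured that $\ex(n,P)=n(\log n)^{O(1)}$ for every acyclic $P$, and they confirmed this in many cases using rules like the following. If $P'$ arises from $P$ by appending a first or last row or column with a single one, then
\begin{equation}\label{eq:col}
\ex(n,P')=O(n+\ex(n,P)\log n).
\end{equation}

\medskip
Kor\'andi, Tardos, Tomon and Weidert \cite{KTTW} obtained weaker bounds for a wider family. Call a cut between two consecutive rows \emph{thin} if at most one column has ones on both sides of it. Thin cuts between columns are defined symmetrically. A pattern with one row is \emph{class-$s$} for every $s\ge0$. Any other pattern is class-$s$, for $s\ge1$, if a thin cut divides its rows into two class-$(s-1)$ patterns. A pattern is \emph{vertically degenerate} if it is class-$s$ for some $s$. The main theorem of \cite{KTTW} gives $\ex(n,P)\le n2^{O(\log^{s/(s+1)}n)}$ for class-$s$ patterns. It applies with $s=2$ to the first two trees below, and it does not apply to the third or its transpose.
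\[
Q_1=\begin{pmatrix}1&&1&\\1&&&1\\&1&&1\end{pmatrix},\qquad
Q_2=\begin{pmatrix}&1&&1\\1&&1&\\1&&&1\end{pmatrix},\qquad
Q_3=\begin{pmatrix}1&&&1\\&1&&\\1&&1&\\&1&&1\end{pmatrix}.
\]
Pettie and Tardos \cite{PeT25} later disproved the Pach--Tardos conjecture. They gave the lower bound $n2^{\Omega(\sqrt{\log n})}$ for a family of patterns including $Q_1$ and $Q_2$, which for $Q_1$ matches an upper bound from \cite{KTTW}. They proposed the following replacement.

\begin{conjecture}[Pettie--Tardos \cite{PeT25}]\label{conj}
Every acyclic pattern $P$ satisfies $\ex(n,P)\le n^{1+o(1)}$ (weak form), and even $\ex(n,P)\le n2^{O(\sqrt{\log n})}$ (strong form).
\end{conjecture}

Gishboliner and Li \cite{GL} recently proved the weak form, with the bound $n^{1+O(1/\log\log n)}$. Our starting point is a short proof of the strong form. Its analogue for edge-ordered forests is due to Kucheriya and Tardos \cite{KT}.

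\begin{theorem}\label{thm:upper}
Every acyclic pattern $P$ satisfies $\ex(n,P)\le n2^{O(\sqrt{\log n})}$.
\end{theorem}

Another version of the preprint \cite{GL} announces the strong form as well. We have not seen that argument, and we claim no priority for Theorem~\ref{thm:upper}. Our two main results go beyond Conjecture~\ref{conj}. The first one decides, for every tree, whether Theorem~\ref{thm:upper} is sharp and whether the original conjecture of Pach and Tardos holds. Call $P$ \emph{doubly degenerate} if both $P$ and $P^T$ are vertically degenerate.

\begin{theorem}\label{thm:trees}
Let $P$ be a tree.
\begin{enumerate}
\item[(a)] If $P$ is doubly degenerate, say $P$ and $P^T$ are class-$s$ with $s\ge1$, then $\ex(n,P)=O(n\log^{10s}n)$.
\item[(b)] If $P$ is not doubly degenerate, then $\ex(n,P)=n2^{\Theta(\sqrt{\log n})}$.
\end{enumerate}
\end{theorem}

For example, (b) applies to $Q_2$ and $Q_3$. The exponent in (a) has to grow linearly with $s$, as Pettie and Tardos \cite{PeT25} exhibit a doubly degenerate $2\times(t+2)$ tree with extremal function $\Theta(n(\log n/\log\log n)^t)$ for each $t\ge2$.

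F\"uredi, Kostochka, Mubayi and Verstra\"ete \cite{FKMV} characterized the ordered trees of interval chromatic number 2 with linear Tur\'an number, and proved the bound $\Omega(n\log n)$ for all others. Together with \eqref{eq:equiv}, this gives a complete trichotomy.

\begin{corollary}
If $H$ is an ordered tree of interval chromatic number 2 with at least two edges, then $\ex_<(n,H)$ is $\Theta(n)$, $n(\log n)^{\Theta(1)}$ or $n2^{\Theta(\sqrt{\log n})}$.
\end{corollary}

One might expect the same gap for all acyclic patterns. Indeed, none of the sharp bounds listed in the recent paper of Geneson and Pettie \cite{GP} falls between $n(\log n)^{O(1)}$ and $n2^{\Theta(\sqrt{\log n})}$. Our second main result places infinitely many growth rates there.

\begin{theorem}\label{thm:forests}
For every integer $j\ge2$ there is an acyclic pattern $P$ with $\ex(n,P)=n2^{\Theta((\log n)^{1/j})}$.
\end{theorem}

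Section~\ref{sec:upper} proves Theorem~\ref{thm:upper} by an entropy argument. The two parts of Theorem~\ref{thm:trees} are proved in Sections~\ref{sec:polylog} and~\ref{sec:lower}, and Theorem~\ref{thm:forests} in Section~\ref{sec:forests}. Section~\ref{sec:remarks} lists some questions that remain.

\medskip
\noindent{\bf Notation.} Logarithms are binary, $[n]=\{1,\dots,n\}$, and implied constants may depend on the pattern. In proofs of upper bounds we assume, as we may, that $n=2^L$ for a large integer $L$. The \emph{dyadic intervals of level $t$} are the $2^t$ intervals of equal length that partition $[n]$. For an interval $J$ of columns, $P[J]$ consists of these columns and the rows having a one in them. We call $J$ \emph{connected} if the graph of $P[J]$ is connected.

\section{The general upper bound}\label{sec:upper}

In this section we prove Theorem~\ref{thm:upper}. As in \cite{GL}, the pattern is embedded by a tree-indexed random walk, once we have ordered classes of rows and of columns that every step reaches with fair probability. Here the classes are random. We have $\Theta(\sqrt L)$ ways to define them on each side, and we show that a typical choice on one side hardly disturbs a typical choice on the other.

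By adding ones we may assume that $P$ is a tree. Let $k$ be its total number of rows and columns, $K=2k-1$, and $\ell=\lceil C\sqrt L\rceil$ for a large constant $C=C(k)$. We show that every $n\times n$ matrix $A$ of weight at least $2K^\ell n$ contains $P$. After repeatedly erasing light rows and columns, we may assume that $A\neq0$ and that each nonzero row or column has at least $K^\ell$ ones.

Represent a one in position $(x,y)$ by the square $[x-1,x]\times[y-1,y]$, and let $(X,Y)$ be a uniformly random point in the union of these squares. Given $X$, cut $J_0=[0,n]$ into $K$ intervals that contain $Y$ with equal probability. Cut each of them in the same way, and continue to depth $\ell$. All these intervals have length at least 1. Let $J_j$ be the interval of depth $j$ containing $Y$, and let $\eta_j\in[K]$ be its position among the children of $J_{j-1}$. Given $X$, the digits $\eta_1,\dots,\eta_\ell$ are independent and uniform.

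In each child $I$ of $J_{j-1}$ in an even position, taken as a closed interval, pick the least multiple of $2^{\lfloor\log|I|\rfloor}$. Let $\tau_j$ be the list of these $k-1$ integers. It is a function of $X,\eta_1,\dots,\eta_{j-1}$. It divides the columns into $k$ consecutive \emph{classes}, and if $\eta_j=2c-1$, then $Y$ almost surely lies in class $c$. Exchanging rows and columns, we define digits $\xi_i$ and lists $\sigma_i$ that locate $X$ given $Y$. We write $\Ent$ for entropy.

\begin{lemma}\label{lem:entropy}
There are $i,j\in[\ell]$ such that, with $Z=(\sigma_i,\tau_j)$, both $\Ent(\xi_i\mid Y,Z)$ and $\Ent(\eta_j\mid X,Z)$ are at least $\log K-3K/C^2$.
\end{lemma}

\begin{proof}
To describe $\tau_j$ given $Y$, first specify $\lceil\log|J_{j-1}|\rceil$, and $\lfloor\log|I|\rfloor$ for each even child $I$. This takes $O(\log L)$ bits. The integer picked in $I$ is within distance $|J_{j-1}|$ of $Y$, so it takes at most $\log(|J_{j-1}|/|I|)+4$ further bits. Since $J_j$ is a uniformly random child of $J_{j-1}$,
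\[ \Ent(\tau_j\mid Y)\le K\,\E\log\frac{|J_{j-1}|}{|J_j|}+O(\log L). \]
Summing over $j$ gives $\sum_j\Ent(\tau_j\mid Y)\le KL+O(\ell\log L)$.

As $\sigma_i$ is a function of $Y,\xi_1,\dots,\xi_{i-1}$, the chain rule gives, for every $j$,
\[ \sum_{i=1}^\ell\Ent(\xi_i\mid Y,\sigma_i,\tau_j)\ge\Ent(\xi_1,\dots,\xi_\ell\mid Y,\tau_j)\ge\ell\log K-\Ent(\tau_j\mid Y). \]
So the nonnegative quantities $\log K-\Ent(\xi_i\mid Y,\sigma_i,\tau_j)$ add up to at most $KL+O(\ell\log L)$ over all $\ell^2$ pairs $(i,j)$. The same holds for $\log K-\Ent(\eta_j\mid X,\sigma_i,\tau_j)$. For some pair, the sum of the two is therefore at most $2K/C^2+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix $i,j$ as in the lemma. Given $Z$, call a value of $Y$ \emph{bad} if some value of $\xi_i$ has probability below $1/(2K)$ conditioned on $Y$ and $Z$. By Pinsker's inequality, such a conditional distribution has entropy at most $\log K-1/(2K^2)$. Hence $Y$ is bad with probability at most $6K^3/C^2$. We define bad values of $X$ symmetrically, and the same bound holds.

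List the rows and columns of $P$ as $v_1,\dots,v_k$ so that $v_1$ is a row and every later vertex has exactly one earlier neighbor, its parent. Give $v_1$ a dummy column $v_0$ as its parent. Sample $Z$, and sample an image of $v_0$ from the law of $Y$ given $Z$. Then sample the images of $v_1,\dots,v_k$ in turn, each from the law of $X$ or $Y$ given $Z$ and the image of the parent. Every edge, together with $Z$, is then distributed as $(X,Y,Z)$. So the ones of $P$ land on ones of $A$, and the probability that some image is bad is at most $6(k+1)K^3/C^2$.

We want the $c$-th row of $P$ to land in row class $c$, and likewise for columns. Call a step successful if the new image is in the desired class or the image of the parent is bad. Whatever the past, a step is successful with probability at least $1/(2K)$. Choose $C$ so that $6(k+1)K^3/C^2<(2K)^{-k}$. Then with positive probability all steps are successful and no image is bad, and we obtain a copy of $P$.
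\end{proof}

\section{Doubly degenerate trees}\label{sec:polylog}

We begin with a regularization lemma that will also be used in Section~\ref{sec:forests}. Suppose we are given \emph{checkpoints} $0=s_0<\dots<s_K\le L$ for the rows and $0=t_0<\dots<t_K\le L$ for the columns. An \emph{$i$-interval} is a dyadic interval of rows of level $s_i$, or of columns of level $t_i$. Two ones in the same row are \emph{$i$-siblings} if their columns lie in the same $(i-1)$-interval but in different $i$-intervals. The same term applies to ones in the same column, so we can speak of left, right, upper and lower $i$-siblings.

Let $E$ be a set of ones. We say that $e\in E$ is \emph{$R$-spread} in $E$ if the following holds for every $i\in[K]$, and also with rows and columns exchanged: among the members of $E$ that share the row and the $(i-1)$-interval of columns of $e$, at most a $1/R$ fraction share its $i$-interval of columns.

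\begin{lemma}\label{lem:reg}
For all $K,h\ge1$ there is a $C$ with the following property. If $R\ge C$ and $A$ is an $n\times n$ matrix with $w(A)\ge n(CRL^5)^{2K}$, then there are checkpoints and nonempty sets of ones $E\supseteq E_0\supseteq\dots\supseteq E_h$ such that $|E_h|\ge|E|/C$ and
\begin{enumerate}
\item[(i)] every member of $E_0$ is $R$-spread in $E$;
\item[(ii)] for all $j\in[h]$ and $i\in[K]$, every member of $E_j$ has a left, a right, an upper and a lower $i$-sibling in $E_{j-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R_1=2^{10}KRL^4$. For a one $e$, let $w_t(e)$ count the ones that share its row and its level-$t$ interval of columns. Discard $e$ if $w_0(e)<w(A)/(8n)$, or if $w_t(e)<w_{t-1}(e)/(8L)$ for some $t$. Each of the two rules discards at most $w(A)/8$ ones, so at least half of the ones survive these rules and their transposes.

For a survivor $e$, set $t_0=0$ and let $t_i$ be the least $t$ with $w_t(e)\le w_{t_{i-1}}(e)/R_1$. Then $w_{t_i}(e)>w_{t_{i-1}}(e)/(8LR_1)$. For large $C$ we have $w_0(e)\ge(8LR_1)^{2K}$, while $w_L(e)=1$, so $t_1,\dots,t_{2K}$ exist. Define $s_1,\dots,s_{2K}$ symmetrically. By pigeonhole, these $4K$ numbers are the same on a set $E$ of at least $w(A)/(2L^{4K})$ survivors.

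For $e\in E$, define $w'_t(e)$ like $w_t(e)$ but counting only members of $E$, and let $\delta_i=w'_{t_i}(e)/w_{t_i}(e)\le1$. Discard $e$ if $\delta_0<|E|/(16w(A))$, or if $\delta_i<\delta_{i-1}/(32K)$ for some $i\in[2K]$. Each rule discards at most $|E|/16$ members, so at least $3|E|/4$ survive these rules and their transposes. Call $i$ \emph{good} for a survivor $e$ if $w'_{t_i}(e)\le w'_{t_{i-1}}(e)/R$. If $i$ is not good, then $\delta_i>\delta_{i-1}R_1/R$. At least $K$ indices are good, since otherwise
\[ \delta_{2K}>\frac1{32L^{4K}}\,(2^{10}KL^4)^K(32K)^{-K}\ge1. \]
The same is true in the transposed direction. So we find $E_0\subs E$ with $|E_0|\ge|E|/2^{4K+1}$ whose members have $K$ common good indices in each direction. Keep only the checkpoints with these indices, along with $s_0$ and $t_0$, and renumber them. As $w'_t(e)$ is monotone in $t$, property (i) holds.

Let $E_j$ consist of the members of $E_{j-1}$ that have all $4K$ kinds of siblings in $E_{j-1}$. Within one row and one $(i-1)$-interval, the members of $E_{j-1}$ lacking a right $i$-sibling in $E_{j-1}$ lie in a single $i$-interval. By (i) there are at most $|E|/R$ such members altogether. Thus $|E_{j-1}\setminus E_j|\le4K|E|/R$, and $|E_h|\ge|E|/2^{4K+2}$ if $C$ is large.
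\end{proof}

Note that if $P$ is a tree and $J$ is a connected interval of columns, then a thin cut of $P[J]$ divides $J$ into two connected intervals that share exactly one row. Indeed, a path that leaves one side and returns to it would use two rows crossing the cut.

\begin{proof}[Proof of Theorem~\ref{thm:trees}(a)]
Apply Lemma~\ref{lem:reg} with $K=s$, $h=w(P)$ and $R=C$ to a matrix of weight at least $n(C^2L^5)^{2s}$. The columns of $P$ can be separated in $s$ rounds, where each round makes a thin cut in every part with more than one column. All parts are connected. Let $i(y,y')$ be the round that separates columns $y$ and $y'$, and use the same notation for rows.

We map the rows and columns of $P$ to those of $A$ so that any two ones $(x,y)$ and $(x,y')$ of $P$ go to $i(y,y')$-siblings in the correct order, and likewise for two ones in a column. List the ones of $P$ so that every initial segment forms a tree, and map the first one into $E_h$. We will map the $j$-th one into $E_{h+1-j}$.

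Suppose the next one is $(x,y')$ and, say, the column $y'$ is new. Among the earlier ones in row $x$, choose $(x,y)$ with $i=i(y,y')$ as large as possible. Map $(x,y')$ to an $i$-sibling of the image of $(x,y)$ on the correct side. Let $(x,y'')$ be another earlier one. If $i(y'',y')=i$, then $i(y'',y)>i$, so the images of $y''$ and $y$ share an $i$-interval. If $i(y'',y')=i'<i$, then $i(y'',y)=i'$, and the images of $y$ and $y'$ share an $i'$-interval. In both cases $(x,y'')$ and $(x,y')$ are related as required.

A part of the columns that is present after round $i$ is connected, so it is mapped into a single $i$-interval. When a part is cut in round $i$, the row shared by the two sides forces them into distinct $i$-intervals in the correct order. So the map is strictly increasing on columns, and similarly on rows.
\end{proof}

\section{The remaining trees}\label{sec:lower}

The upper bound in Theorem~\ref{thm:trees}(b) is Theorem~\ref{thm:upper}. For the lower bound we may assume, by transposing, that $P^T$ is not vertically degenerate. Let $k\ge2$ be the number of rows of $P$. We use a variant of the matrix of Pettie and Tardos \cite{PeT25}, thinned out at random so that nearby rows have unrelated slopes.

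Let $b\ge1$, $m=2^{5bk}$ and $N=(3m)^b$. The columns are the words in $[3m]^b$ in lexicographic order. A letter is \emph{low} if it is at most $m$, and \emph{high} otherwise. A potential row is a pair $(\sigma,r)$ with \emph{slope} $\sigma\in\{m+1,\dots,2m\}$ and $r\in[m]^b$. Its ones are in the $2^b$ columns $y$ with $y_i\in\{r_i,r_i+\sigma\}$ for all $i$.

\begin{lemma}\label{lem:slopes}
There is a set of between $N/2$ and $N$ rows with the following property. If $x_1,\dots,x_j$ are distinct rows in the set, $j\le k$, and any two consecutive ones have a one in a common column, then their slopes satisfy no nontrivial linear relation with coefficients in $\{-1,0,1\}$.
\end{lemma}

\begin{proof}
Choose $N$ rows independently and uniformly. By truncating, it suffices to destroy the sequences with $2\le j\le k$ in which the slope of $x_j$ is one of the at most $3^{j-1}$ signed sums of earlier slopes. A column and a slope determine at most one row. So a random row has a given slope and shares a column with a given row with probability at most $2^b/m^{b+1}=6^b/(Nm)$. The expected number of such sequences is thus at most $\sum_{j=2}^kN(3\cdot6^b)^{j-1}/m\le N/2$. Take an outcome with at most $N/2$ of them and delete a row from each.
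\end{proof}

Let $M^+$ and $M^-$ consist of these rows, sorted by increasing and by decreasing slope.

\begin{lemma}\label{lem:signs}
At least one of $M^+$ and $M^-$ does not contain $P$.
\end{lemma}

\begin{proof}
Suppose we have a copy of $P$ in each. They induce two copies of $P[J]$ for every connected interval $J$ with $|J|\ge2$. In either copy, look at the first coordinate in which the columns are not all equal. The letters in this coordinate are weakly increasing along $J$, and they divide $J$ into \emph{blocks}, low ones followed by high ones. A row meets either one block, or one low and one high block. In the second case we call it \emph{crossing}, and its slope is the difference of the two letters.

Every block is connected. To see this, follow the path in $P[J]$ between two of its columns. Each row on the path changes the letter by zero or by plus or minus its slope. The total change is zero, so by Lemma~\ref{lem:slopes} the path stays in the block. As $P$ is a tree, it follows that no two crossing rows join the same pair of blocks.

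Call a copy of $P[J]$ \emph{thick} if its first and last blocks each meet at least two crossing rows. Making thin cuts for as long as possible, we reach a connected interval $J$ with $|J|\ge2$ such that $P[J]$ has no thin cut between columns. Both copies of this $P[J]$ are thick. Now let $J$ be a minimal connected interval that has a thick copy, and let $F$ and $T$ be the first and last blocks of that copy.

We claim that no connected interval $J'\subsetneq J$ meets both $F$ and $T$. Such an interval would meet every block. If a row $x$ joins blocks $B$ and $B'$, then the unique path from $J'\cap B$ to $J'\cap B'$ passes from $B$ to $B'$ through $x$, and it lies in $P[J']$. So $x$ remains crossing in $P[J']$, and the copy of $P[J']$ is thick, contrary to minimality.

Consider the other copy of $P[J]$, with first block $F'$ and last block $T'$. Either all low columns of the thick copy are low in the other copy, or all its high columns are high there. Assume the former. In either copy, a connected interval of low columns lies in one block. Hence $F\subs F'$, and if $F'\ne F$, then $F'$ contains all low columns of the thick copy. These include two blocks joined to $T$, and the path between them passes through $T$. So the connected interval $F'\subsetneq J$ would meet $T$, contradicting the claim. Therefore $F'=F$.

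Take two crossing rows $x,x'$ meeting $F$, with ones in columns $y<y'$ outside $F$, respectively. In both copies, $y$ and $y'$ lie in different high blocks, so $x$ has a smaller slope than $x'$. This is impossible, because $M^+$ and $M^-$ are sorted in opposite ways. In the remaining case the same argument gives $T'=T$, and two crossing rows meeting $T$ yield the contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}(b)]
Take $b=\lfloor\sqrt{\log n/(6k)}\rfloor$, so that $N\le2^{6kb^2}\le n$. Place $\lfloor n/N\rfloor$ copies of the matrix from Lemma~\ref{lem:signs} along a diagonal, and pad with zeros. The result avoids $P$, which is connected, and has weight at least $n2^{b-2}$.
\end{proof}

\section{Forests of intermediate growth}\label{sec:forests}

We prove Theorem~\ref{thm:forests} by induction, with a slightly stronger lower bound. An \emph{immersion} of a pattern $Q$ in a matrix is a pair of weakly increasing maps, on the rows and on the columns, that take ones to ones, such that two ones in a common row or column have different images. Every copy is an immersion. Let $0<a\le1$. A pattern $Q$ without zero rows or columns has \emph{exponent $a$} if $\ex(m,Q)\le m2^{O(\log^am)}$, and for all large $m$ some $m\times m$ matrix of weight $m2^{\Omega(\log^am)}$ admits no immersion of $Q$.

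\begin{proposition}\label{prop}
If $Q$ has exponent $a$, then some acyclic pattern $P$ has exponent $a/(1+a)$.
\end{proposition}

The $2\times2$ all-ones pattern has exponent 1, since its extremal function is $\Theta(m^{3/2})$ and all its immersions are copies. So $j-1$ applications of the proposition prove Theorem~\ref{thm:forests}.

The idea is to take all small configurations that cannot occur in a certain product construction, and chain them into a single forest $P$. The product will avoid $P$, while a much denser matrix will contain one of the configurations, and this will be enough to find all of $P$.

\medskip
A \emph{template} is a pattern whose rows are divided into intervals, called \emph{groups}, with the following properties. The first and last columns have two ones each. Every other column, called \emph{inner}, has a single one. Every row has a one in an inner column. Finally, every cut between columns is crossed by a row with ones on both sides.

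A \emph{board} is a properly edge-colored ordered bipartite graph, with \emph{low} vertices preceding \emph{high} vertices, whose low-by-high adjacency matrix admits no immersion of $Q$. A \emph{drawing} of a template on a board consists of a weakly increasing map $\varphi$ from the columns to the vertices and an edge $e_x$ for each row $x$, such that
\begin{itemize}
\item the first column is mapped to a low vertex and the last to a high vertex;
\item $\varphi(y)\in e_x$ whenever there is a one at $(x,y)$;
\item rows in different groups receive edges of different colors.
\end{itemize}
A template with no drawing on any board is an \emph{obstruction}. An example has three rows in separate groups, with ones in columns $\{1,3,5\}$, $\{1,4\}$ and $\{2,5\}$. The first row would get the same edge as the second if $\varphi(3)$ is high, and as the third if $\varphi(3)$ is low.

Let $F_1,\dots,F_N$, with $N\ge2$, list all obstructions with at most $q=4w(Q)+10$ inner columns. Let $\alpha_i,\gamma_i$ be the rows of the ones in the first column of $F_i$, and $\beta_i,\delta_i$ those for the last column. Record the inner columns of $F_i$ as a word $\omega_i$, each column being represented by the row of its one. The \emph{main rows} of $P$ are the rows of $F_1,\dots,F_N$, in this order. Its columns are
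\[ \{\alpha_1,\gamma_1\},\ \omega_1,\ \alpha_2\gamma_2\alpha_2,\ \beta_1\delta_1\beta_1,\ \omega_2,\ \alpha_3\gamma_3\alpha_3,\ \beta_2\delta_2\beta_2,\ \omega_3,\ \dots,\ \omega_N,\ \{\beta_N,\delta_N\}, \]
where braces denote a column with two ones. The \emph{opening} of $F_i$ is the triple $\alpha_i\gamma_i\alpha_i$, or the first column if $i=1$. Its \emph{closing} is $\beta_i\delta_i\beta_i$, or the last column if $i=N$. Finally, after the last row $x$ of each group of each $F_i$ we insert an \emph{extra row}. It has a single one, in the column of some occurrence of $x$ in $\omega_i$.

The extra rows are leaves, and only two columns meet more than one main row. These two columns meet disjoint pairs of rows, so $P$ is acyclic. Also, every cut between columns of $P$ is crossed by a row.

\begin{lemma}\label{lem:flower}
For large $n$, some $n\times n$ matrix of weight $n2^{\Omega(\log^{a/(1+a)}n)}$ admits no immersion of $P$.
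\end{lemma}

\begin{proof}
Let $\log m=\lfloor\log^{1/(1+a)}n\rfloor$. Take an $m\times m$ matrix with no immersion of $Q$ and weight at least $2tm$, for an integer $t=2^{\Omega(\log^am)}$. We extract large matchings from its graph by an argument of Pyber \cite{Py}. Pass to a subgraph of minimum degree at least $t$, and keep exactly $t$ edges at each vertex of its larger side $S$. By Hall's theorem, a minimal nonempty $S'\subs S$ with at most $|S'|$ neighbors is perfectly matched to its neighborhood. Remove this matching and repeat with $S'$ in place of $S$. This gives $t$ disjoint matchings with nested vertex sets, and at least $t/(\log m+1)$ consecutive ones have sizes within a factor of 2.

Let $b=\lfloor c\log^am\rfloor$ for a small constant $c>0$, and use $4^b$ of these matchings as color classes. We get a board with $m'\le m$ vertices on each side and at least $m'/2$ edges of each color.

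Define a matrix $M$ whose columns are the $(2m')^b$ words of length $b$ over the vertices, in lexicographic order. There are at least $4^b(m'/2)^b=(2m')^b$ sequences $(e_1,\dots,e_b)$ of edges of a single color. Take $(2m')^b$ of them as rows, sorted by color. Such a row has ones in the $2^b$ columns $y$ with $y_i\in e_i$ for all $i$. Distinct rows with a one in a common column have different colors.

Suppose that $P$ is immersed in $M$. Take the first coordinate in which the images of its columns are not all equal. Reading off this coordinate gives a weakly increasing, nonconstant map $\varphi$ on the columns of $P$, and an edge $e_x$ for each row $x$. An extra row and the row before it have distinct images sharing a column. Hence main rows in different groups get different colors. Some row crosses a cut at which $\varphi$ changes, so the first column is low and the last is high.

Let $i$ be the largest index such that the opening of $F_i$ is entirely low. Then the closing of $F_i$ is entirely high, because for $i<N$ it comes after the opening of $F_{i+1}$. Since an edge has just one low and one high end, $\varphi$ is constant on the opening and on the closing of $F_i$. This gives a drawing of $F_i$, a contradiction.

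For small $c$ we have $(2m')^b\le n$. Place as many copies of $M$ as possible along the diagonal of an $n\times n$ matrix, giving weight at least $n2^{b-1}$. Every cut between columns of $P$ is crossed by a row, so an immersion would lie within one copy.
\end{proof}

For the upper bound we need a simple fact about colorings.

\begin{lemma}\label{lem:color}
Let $G$ be an edge-colored bipartite multigraph with sides $U,V$. Suppose that each color appears at most $p$ times at any vertex of $U$ and at most $p'$ times at any vertex of $V$. If every properly colored subgraph has at most $D$ times as many edges as vertices, then $G$ has at most $4D(p|U|+p'|V|)$ edges.
\end{lemma}

\begin{proof}
Assume $p\ge p'$, and process the vertices $v\in V$ one by one. An edge $uv$ is \emph{free} if no edge of its color has yet been chosen at $u$. If the free edges at $v$ have at least $2D$ colors, choose one free edge of each of these colors. Otherwise skip $v$. The chosen edges are properly colored, so their number $f$ satisfies $f\le D(|U|+f/(2D))$, that is, $f\le2D|U|$. At most $(p+p')f\le4Dp|U|$ edges share a color and an endpoint with a chosen edge. Any other edge was free at a skipped vertex, and there are at most $2Dp'|V|$ of those.
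\end{proof}

The next lemma completes the proof of Proposition~\ref{prop}.

\begin{lemma}\label{lem:fupper}
We have $\ex(n,P)\le n2^{O(\log^{a/(1+a)}n)}$.
\end{lemma}

\begin{proof}
Let $Q^+$ be the block-diagonal pattern with blocks $(1),Q,(1)$. Put $\lambda=\lceil L^{1/(1+a)}\rceil$ and $D=\max_{m\le2^\lambda}\ex(m,Q^+)/m$. Four applications of \eqref{eq:col} give $\log D=O(\lambda^a)$. Let $K-2$ be at least $q$ and at least both dimensions of $P$. Take $C=C(K,3)$ from Lemma~\ref{lem:reg}, and let $R=C'L^4D2^{L/\lambda}$ for a large constant $C'$. Then $\log R=O(L^{a/(1+a)})$. So it suffices to find $P$ in a matrix with sets $E\supseteq E_0\supseteq\dots\supseteq E_3$ as in Lemma~\ref{lem:reg}. We call the $(K-2)$-interval of a row its \emph{band}, and its $(K-1)$-interval its \emph{color}.

\medskip\noindent\emph{Step 1: bundles.}
Consider four members of $E_3$ in one row, whose columns $y_1<y_2<y_3<y_4$ lie in different 1-intervals. Let $u$, $v$ and $z$ be the smallest dyadic intervals containing $\{y_1,y_2\}$, $\{y_3,y_4\}$ and all four columns. The four ones form a \emph{bundle} if $u$ and $v$ lie in different halves of $z$ and $\max(|u|,|v|)\ge2^{-\lambda}|z|$.

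Take a maximal family of disjoint bundles. In a fixed row, let $S$ be the set of 1-intervals containing an unused member of $E_3$, and suppose $S\ne\emptyset$. There are $|S|-1$ dyadic intervals with a member of $S$ in each half, and they form a rooted tree under inclusion, with at most two children per node. If a node has two children, then by maximality both are more than $\lambda$ levels below it. So this tree has at most $2^{L/\lambda}$ leaves, and $|S|\le2L2^{L/\lambda}$. By Lemma~\ref{lem:reg}(i), each member of $S$ contains at most a $1/R$ fraction of the members of $E$ in the row. Hence at most $2L2^{L/\lambda}|E|/R\le|E_3|/2$ members of $E_3$ are unused. By pigeonhole there is a family $\B$ of at least $|E|/(8CL^3)$ disjoint bundles in which the levels of $u$, $v$ and $z$ are fixed. We order intervals of the same level from left to right.

A \emph{left partner} of $\alpha\in\B$ is a bundle $\gamma\in\B$ with the same band and the same first column, but a different color, such that $v(\gamma)\le v(\alpha)$. A \emph{right partner} of $\beta\in\B$ is a bundle $\delta\in\B$ with the same band and fourth column, but a different color, such that $u(\delta)\ge u(\beta)$. Among the bundles with a given band and first column, those lacking a left partner all have the color of a bundle with least $v$. By Lemma~\ref{lem:reg}(i), at most $|E|/R$ bundles lack a left partner, and similarly on the right. So the set $\B'$ of bundles with both partners has size at least $|E|/(16CL^3)$.

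\medskip\noindent\emph{Step 2: a core.}
For each band and each $z$, view the corresponding bundles of $\B'$ as colored edges $uv$ of an ordered bipartite multigraph. One side of it has at most $2^\lambda$ vertices. A \emph{core} is a properly colored subgraph of one of these multigraphs that is either a pair of parallel edges or a copy of $Q^+$, with the intervals $u$ as rows. We claim that a core exists.

Otherwise every properly colored subgraph is simple and avoids $Q^+$. If its sides have sizes $m_1\le m_2$, then splitting the larger side shows that it has at most $\lceil m_2/m_1\rceil Dm_1\le D(m_1+m_2)$ edges. For a vertex $u$ on either side, let $W(u)$ count the members of $E$ in the given band and in the columns of $u$. By Lemma~\ref{lem:reg}(i), each color appears at most $W(u)/R$ times at $u$. The values $W(u)$ add up to at most $|E|$ over all the multigraphs. Divide the non-isolated vertices on each side into at most $3L$ classes according to $\lfloor\log W(u)\rfloor$, and apply Lemma~\ref{lem:color} to each pair of classes. We get $|\B'|\le24DL|E|/R$, which is false for large $C'$.

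\medskip\noindent\emph{Step 3: an obstruction.}
Fix a core. Let $\alpha$ be a bundle in it with the leftmost first column $y^-$, and $\beta$ one with the rightmost fourth column $y^+$. Let $\gamma$ be a left partner of $\alpha$ and $\delta$ a right partner of $\beta$. Mark all ones of the core bundles, the first and third ones of $\gamma$, and the second and fourth ones of $\delta$. The first ones of $\alpha,\gamma$ and the fourth ones of $\beta,\delta$ are \emph{anchors}. The other marked ones, of which there are at most $q$, are \emph{inner}.

Replace every inner one that is first in its bundle by a right 2-sibling in $E_2$, and every inner one that is fourth by a left 2-sibling in $E_2$. As $v(\gamma)\le v(\alpha)$ and $u(\delta)\ge u(\beta)$, all inner ones now lie strictly between the 2-intervals of $y^-$ and $y^+$. Next, replace each inner one by a right $i$-sibling in $E_1$ for some $i\ge3$. This keeps it in its 2-interval, and since there are $K-2\ge q$ choices in different columns, we can put the inner ones in distinct columns. No marked one has left its 1-interval, so none has passed the midpoint of any $u$, $v$ or $z$.

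The marked ones now form a template, with the rows grouped by color. (Every cut is crossed by the row of $\alpha$ or of $\beta$.) Suppose that it has a drawing $\varphi$ on some board. Let $\rho$ be the core bundle whose second one is rightmost. In both types of core, $v(\rho)$ is the largest $v$. So the third ones of $\alpha$ and $\gamma$ lie between the second and fourth ones of $\rho$. If the second one of $\rho$ is mapped to a high vertex, then $\varphi$ is constant from there to its fourth one. The rows of $\alpha$ and $\gamma$ then get the same edge, although they are in different groups. So all first and second ones of the core are mapped to low vertices. Symmetrically, all third and fourth ones are mapped to high vertices.

Consequently $\varphi$ takes a single value on the first two ones of each core bundle. These two ones lie on opposite sides of the midpoint of $u$, so by monotonicity the value depends only on $u$. Call it $\varphi(u)$, and define $\varphi(v)$ likewise. The row of a core bundle gets the edge $\varphi(u)\varphi(v)$. Two core bundles sharing $u$ or $v$ are in different groups, so they get different edges. This is absurd for a parallel pair, and for a copy of $Q^+$ it gives an immersion of $Q$ in the board. Thus our template is an obstruction, say $F_i$.

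\medskip\noindent\emph{Step 4: a copy of $P$.}
Map the rows of $F_i$ and the columns of $\omega_i$ to their places in the template. Map the first and last columns of $P$ to $y^-$ and $y^+$.

Map the $j$-th main row preceding $F_i$ to the row of an upper $j$-sibling, in $E_2$, of the anchor of $\alpha$. As $j\le K-2$, these rows are in increasing order, have distinct colors, and lie above the band of the template. Each of them has a member of $E_2$ in column $y^-$, as do the images of $\alpha_i$ and $\gamma_i$.

Now consider the $j$-th column of $P$ strictly between the first column and $\omega_i$. It meets exactly one main row, which precedes $F_i$ or is $\alpha_i$ or $\gamma_i$. Take the member of $E_2$ in the image of this row and in column $y^-$, and use the column of a right $(K+1-j)$-sibling of it in $E_1$. These columns lie to the right of $y^-$ and increase with $j$. They stay in the 2-interval of $y^-$, so they precede the image of $\omega_i$. The main rows after $F_i$ and the columns after $\omega_i$ are handled symmetrically at $y^+$.

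Finally, suppose an extra row follows the main row $x$ and has its one in column $y$. The image of $(x,y)$ is in $E_1$, and we map the extra row to the row of a lower $K$-sibling of it. This row has the color of the image of $x$, so it precedes the image of the next main row. We have found a copy of $P$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Theorems~\ref{thm:upper} and~\ref{thm:trees} give $\ex(n,P)=n2^{\Theta(\sqrt{\log n})}$ for every acyclic pattern with a component that is not doubly degenerate. We have not classified the other forests, and Theorem~\ref{thm:forests} shows that any classification needs infinitely many cases. It would be interesting to know whether an exponent other than $1/j$ can appear in that theorem. The patterns we construct are very large, and we do not know the smallest pattern of intermediate growth.

We made no effort to optimize the constant in Theorem~\ref{thm:upper}, for which our proof gives $2^{O(k\log k)}$ when $P$ has $k$ rows and columns in total. Some dependence on $P$ is unavoidable \cite{PeT25}. The correct dependence remains to be found, as does the exact constant for $Q_1$ and $Q_2$.

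\begin{thebibliography}{9}

\bibitem{FKMV} Z.~F\"uredi, A.~Kostochka, D.~Mubayi and J.~Verstra\"ete, Ordered and convex geometric trees with linear extremal function, arXiv:1812.05750.

\bibitem{GP} J.~Geneson and S.~Pettie, Classification of forbidden 0--1 patterns by their extremal function, arXiv:2611.23333.

\bibitem{GL} L.~Gishboliner and X.~Li, Extremal numbers of acyclic matrices, arXiv:2609.20726.

\bibitem{KTTW} D.~Kor\'andi, G.~Tardos, I.~Tomon and C.~Weidert, On the Tur\'an number of ordered forests, \emph{J. Combin. Theory Ser. A} 165 (2019); arXiv:1711.07723.

\bibitem{KT} G.~Kucheriya and G.~Tardos, A characterization of edge-ordered graphs with almost linear extremal functions, \emph{Combinatorica} 43 (2023).

\bibitem{PT06} J.~Pach and G.~Tardos, Forbidden paths and cycles in ordered graphs and matrices, \emph{Israel J. Math.} 155 (2006), 359--380.

\bibitem{PeT25} S.~Pettie and G.~Tardos, A refutation of the Pach--Tardos conjecture for 0--1 matrices, \emph{Combinatorica} 45 (2025), article 59; arXiv:2407.02638.

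\bibitem{Py} L.~Pyber, Regular subgraphs of dense graphs, \emph{Combinatorica} 5 (1985), 347--349.

\end{thebibliography}

\end{document}
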